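\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{question}[lemma]{Question}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\cA{\mathcal A}
\def\cU{\mathcal U}
\def\eps{\varepsilon}
\def\vf{\varphi}
\def\Int{\operatorname{Int}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{A Poincar\'e--Bendixson theorem\\ for mildly dissipative flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the chain-recurrence classes without equilibria or periodic orbits of $C^2$ volume-contracting flows on three-manifolds, under the mild dissipation condition of Crovisier and Pujals. No cross-section, dominated splitting or bound on the entropy is assumed. Up to an almost one-to-one extension, each such class is an attracting quasi-periodic torus or a solenoid. When the entropy vanishes, the solenoid is the limit of a period-doubling cascade. In particular, a mildly dissipative flow entering a solid torus has an equilibrium or a periodic orbit. We also show that the classification holds at every parameter of almost every finite-parameter family of volume-contracting flows.
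\end{abstract}

\tableofcontents

\section{Introduction}

A bounded orbit of a planar flow accumulates on an equilibrium or on a periodic orbit. This fails in dimension three. The counterexamples to Seifert's conjecture~\cite{Sw,Ku} give smooth flows which enter a solid torus and have no compact orbit, and smooth volume-preserving counterexamples have recently appeared~\cite{V}.

Many flows met in applications contract the volume. For these, experiments suggest that recurrence which is not organized around an equilibrium or a periodic orbit takes only two forms: quasi-periodic tori and limits of period-doubling cascades (see~\cite{E}). Crovisier, Pujals and Tresser~\cite{CPT} confirmed this picture for mildly dissipative diffeomorphisms of the disc with zero entropy, that is, for flows which come with a disc as a global Poincar\'e section. An autonomous flow has in general no such section. In this paper we prove that one exists around every aperiodic piece of the dynamics, and we classify these pieces.

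\paragraph{a -- Mildly dissipative flows.}
Let $X$ be a $C^2$ vector field on an oriented Riemannian three-manifold, with flow $\vf^t$. A compact set $U$ is a \emph{trapping region} if $\vf^t(U)\subset\Int(U)$ for all $t>0$. Its \emph{attractor} is $\bigcap_{t>0}\vf^t(U)$. We work in a fixed trapping region $\cU$ where $X$ is \emph{dissipative}: $\operatorname{div}X<0$ on $\cU$.

An ergodic measure which is not supported on an equilibrium or on a hyperbolic periodic sink has exactly one negative Lyapunov exponent. Almost every point $x$ then has a one-dimensional strong stable manifold $W^s(x)$, which is cut by $x$ into two \emph{branches}.

\begin{definition}
The flow is \emph{mildly dissipative on} an invariant compact set $K$ if, for every such measure on $K$ and almost every $x$, neither branch of $W^s(x)$ is contained in $K$. It is \emph{mildly dissipative} if this holds on the attractor of $\cU$.
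\end{definition}

The property passes to invariant compact subsets. For the suspension of an embedding of the disc, it is the condition introduced in~\cite{CP} and used in~\cite{CPT}.

\paragraph{b -- Aperiodic classes.}
By Conley's theory~\cite{Co}, the $\omega$-limit set of any point of $\cU$ lies in a chain-recurrence class. A class $\Lambda$ is \emph{aperiodic} if it contains no equilibrium and no periodic orbit. A \emph{global section} of $\Lambda$ is a compact surface $S$, transverse to $X$ and meeting every orbit of $\Lambda$, whose first return map is an embedding $f\colon S\to\Int(S)$. We say that $\Lambda$ is:
\begin{itemize}
\item[--] a \emph{generalized irrational torus}, if it has a global section $S$ which is an annulus, $\Lambda\cap S=\bigcap_n f^n(S)$, and there is a continuous semi-conjugacy from $f|_{\Lambda\cap S}$ to an irrational rotation under which almost every point has a single preimage;
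\item[--] a \emph{generalized solenoid}, if it has a global section $S$ which is a disc and contains nested discs $D_k$ with periods $p_k\to\infty$, such that $\Lambda\cap S=\bigcap_k\bigcup_j f^j(D_k)$ and almost every point of the odometer $\varprojlim\ZZ/p_k\ZZ$ has a single preimage in $\Lambda\cap S$.
\end{itemize}
Here $D_k$ has period $p_k$ if its first $p_k$ iterates are pairwise disjoint and $f^{p_k}(D_k)\subset\Int(D_k)$.

\begin{theorem}\label{t.main}
Let $\Lambda$ be a chain-recurrence class of a dissipative $C^2$ flow in dimension three, and assume that the flow is mildly dissipative on $\Lambda$. Then:
\begin{itemize}
\item[--] either $\Lambda$ contains an equilibrium or a periodic orbit,
\item[--] or $\Lambda$ is a generalized irrational torus,
\item[--] or $\Lambda$ is a generalized solenoid.
\end{itemize}
\end{theorem}

Thus an aperiodic class is uniquely ergodic and is a \emph{quasi-attractor}, \emph{i.e.,} it has a basis of trapping neighborhoods. Both types occur: take an attracting linear torus, or suspend the example of~\cite{GST}. The assumption is also necessary for the last two conclusions, since they imply $W^s(x)\cap\Lambda=\{x\}$ almost everywhere.

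\paragraph{c -- Periodic orbits and period doubling.}
Tori are excluded by the topology in the most common situations. This gives a positive answer to Seifert's problem in our class.

\begin{corollary}\label{c.seifert}
Assume that the flow is mildly dissipative on each aperiodic class, and that
\begin{itemize}
\item[--] either $\cU$ is a manifold with $H^2(\cU;\QQ)=0$, for instance a solid torus,
\item[--] or $X$ is a vector field on $\RR^3$ whose divergence is everywhere negative.
\end{itemize}
Then every aperiodic class is a generalized solenoid, and each of its neighborhoods contains a periodic orbit. In particular $\cU$ contains an equilibrium or a periodic orbit.
\end{corollary}

Once a disc section has been found, the results of~\cite{CPT} apply to autonomous flows.

\begin{corollary}\label{c.doubling}
Let $\Lambda$ be a generalized solenoid. If the flow is mildly dissipative and has zero topological entropy on the attractor of a trapping neighborhood of $\Lambda$, then $p_{k+1}/p_k$ is a power of $2$ for all large $k$.
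\end{corollary}

\paragraph{d -- Families.}
The failure of mild dissipation near an aperiodic class has infinite codimension. The following statement is one of prevalence, in the sense of~\cite{HSY}.

\begin{theorem}\label{t.family}
Let $r\geq2$ be an integer and $(X_p)_{p\in[0,1]^d}$ a $C^r$ family of dissipative vector fields, pointing inwards along the boundary of a compact manifold $\cU$. Any $C^r$-neighborhood of the zero vector field carries a probability measure with the following property. For almost every $\zeta$ and for \emph{every} $p$, each aperiodic class of $X_p+\zeta$ has a compact neighborhood on whose maximal invariant set the flow is mildly dissipative.
\end{theorem}

Hence, for typical families, Theorem~\ref{t.main} and its corollaries apply at all parameters with no assumption on the stable manifolds. This includes the parameters at which the transition to chaos takes place.

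We have not removed the assumption for each individual flow, and we do not describe the classes which contain an equilibrium or a periodic orbit.

\begin{question}
Is every dissipative $C^2$ flow mildly dissipative on its aperiodic classes?
\end{question}

\paragraph{e -- Earlier results.}
Known versions of the Poincar\'e--Bendixson theorem in higher dimension rely on a structure which makes the limit sets planar, as for competitive systems~\cite{H} and monotone cyclic feedback systems~\cite{MS}. Contraction of two-dimensional areas, a much stronger condition than ours, rules out closed orbits in simply connected regions (see~\cite{Sm,A}). If the linear Poincar\'e flow has a dominated splitting, aperiodic minimal sets are normally hyperbolic irrational tori~\cite{PS,AR,CY}. Domination excludes the tangencies which occur in critical tori and in solenoids.

The closest works are~\cite{CP,CPT}. From them we take the idea of using Pesin stable curves as walls which cut the attractor. Their arguments require a return map on a disc which these walls separate.

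\paragraph{f -- Summary of the proof.}
Without a section, a small transverse arc need not come back as an arc: the return times of its points may drift apart without bound. The proof consists in controlling this tearing.

We cover the class by transverse \emph{boxes} crossed by stable curves, and observe that an arc can only be torn if one of its images crosses many of these curves. This already shows that $\Lambda$ is a quasi-attractor. Since lengths grow subexponentially, crossings cannot reproduce at a definite rate. Hence either no continuum of $\Lambda$ crosses the walls, or some continuum crosses them and travels forever in one piece. The first case gives a section at once. In the second, a finite-time stable manifold argument shows that the limit set of the continuum is attracting, so that it equals $\Lambda$. The measure of the set of points which travel together with $x$ can only increase along the orbit of $x$, so it is constant, and this forces $W^s(x)\cap\Lambda=\{x\}$. A section is then obtained by sliding along an orbit between two walls.

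\paragraph{g -- Organization of the paper.}
Boxes are built in Section~\ref{s.boxes}, and Section~\ref{s.quasi} shows that $\Lambda$ is a quasi-attractor. Sections~\ref{s.itin} to~\ref{s.attract} deal with continua which travel in one piece. The section is constructed in Section~\ref{s.section}. Theorem~\ref{t.main} and its corollaries are proved in Section~\ref{s.class}, and Theorem~\ref{t.family} in Section~\ref{s.family}.

\section{Stable curves and boxes}\label{s.boxes}

Until Section~\ref{s.family}, $\Lambda$ is an aperiodic class on which the flow is mildly dissipative.

A \emph{continuum} is a compact connected set. We use two standard facts. A non-trivial continuum has arbitrarily small non-trivial subcontinua through each of its points. If a continuous real function on a continuum covers a compact interval, it maps some subcontinuum exactly onto that interval.

\subsection{Lyapunov exponents}

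We recall some facts from Pesin theory~\cite{BP}. Let $\mu$ be an ergodic measure, with no equilibrium in its support, having exactly one negative exponent $-2\lambda$. For almost every $x$:
\begin{itemize}
\item[(P1)] The set $W^s(x)$ of points $y$ such that $d(\vf^tx,\vf^ty)\to0$ exponentially is an injectively immersed $C^1$ curve transverse to $X$. A set of full measure is a countable union of compact \emph{blocks}, on each of which a local arc $W^s_{loc}(x)$ varies continuously in the $C^1$ topology and $\vf^t(W^s_{loc}(x))$ has length at most $Ce^{-\lambda t}$.
\item[(P2)] For any $\lambda'>0$ there is $r>0$ such that a point $y$ with $d(\vf^tx,\vf^ty)\leq re^{-\lambda't}$ for all $t\geq0$ belongs to $W^s_{loc}(x)$.
\item[(P3)] For any $C_1$ there are $C_2$ and a compact arc of $W^s(x)$ such that, for all $n$, a point $y$ with $d(\vf^tx,\vf^ty)\leq C_1e^{-\lambda t}$ on $[0,n]$ is $C_2e^{-\lambda n/2}$-close to that arc.
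\end{itemize}
The last two properties are read in Lyapunov charts. The size of the charts, and the distance to the stable manifold inside them, can only decay at an arbitrarily small exponential rate. Note also that if $x$ is recurrent and not periodic, an orbit meets $W^s(x)$ at most once.

The next lemma does not use mild dissipation.

\begin{lemma}\label{l.neutral}
Every ergodic measure on $\Lambda$ has one negative and two zero exponents. For any $\eps>0$ there are $C>0$ and a neighborhood of $\Lambda$ such that $\|D\vf^t(y)\|\leq Ce^{\eps t}$ whenever $\vf^{[0,t]}(y)$ stays in that neighborhood.
\end{lemma}
\begin{proof}
The exponent along $X$ vanishes and the sum of the other two is negative. If both were negative, the measure would be supported on a periodic sink~\cite{Ca}. If one were positive, the measure would be hyperbolic. By Katok's closing lemma (\cite{Ka}, and~\cite{LY,BCL} for flows) it would be homoclinically related to a periodic orbit, which would belong to $\Lambda$. The uniform bound follows from the semi-uniform subadditive ergodic theorem~\cite{Sr} and continuity.
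\end{proof}

By~\cite{Co}, $\Lambda$ is connected and has a basis of neighborhoods $U\setminus V$, where $U,V$ are trapping regions ($V$ may be empty). Let $\Lambda^u$ be the intersection of the trapping regions containing $\Lambda$. It is the set of points reached from $\Lambda$ by pseudo-orbits with arbitrarily small jumps. Hence $W^s(x)\cap\Lambda^u\subset\Lambda$ for $x\in\Lambda$.

\subsection{Boxes}

On a surface transverse to $X$, an invariant measure $\mu$ induces a \emph{transverse measure} $\nu$, invariant under the holonomies of the flow. When $\mu$ is supported on $\Lambda$, the measure $\nu$ has no atom. The \emph{stable curve} of a point $x$ of the surface is the projection along the flow of a small arc of $W^s(x)$ around $x$.

\begin{definition}
A \emph{box} for an ergodic measure $\mu$ on $\Lambda$ is a closed $C^1$ rectangle $R$ transverse to $X$, together with a compact set $A\subset R\cap\Lambda$ contained in a block, such that $\nu(A)>0$ and:
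\begin{itemize}
\item[--] the horizontal sides of $R$ are disjoint from $\Lambda^u$,
\item[--] the stable curve of each $a\in A$ crosses $R$ along a graph $W(a)\ni a$ over the vertical coordinate, disjoint from the vertical sides.
\end{itemize}
The arcs $W(a)$ are called \emph{chords}. For $y\in R$ we set
$$h(y)=\nu\{a\in A:\ W(a)\text{ is on the left of }y\}\,/\,\nu(A).$$
A point $a\in A$ is \emph{regular} if $0<h(a)<1$, if $h^{-1}(h(a))=W(a)$, and if both halves of $W(a)$ contain points outside $\Lambda$ arbitrarily close to $a$.
\end{definition}

\begin{lemma}\label{l.box}
Any transverse surface with $\nu\neq0$ contains arbitrarily small boxes for $\mu$. The function $h$ is continuous and sends the normalized measure $\nu|_A$ to the Lebesgue measure. Almost every point of $A$ is regular.
\end{lemma}
\begin{proof}
By mild dissipation, the maximal arc of $W^s(x)$ which contains $x$ and lies in $\Lambda$ is compact. Its length $\ell(x)$ satisfies $\ell(\vf^tx)\to0$, so $\ell=0$ almost everywhere by recurrence. Both branches therefore have points outside $\Lambda$, hence outside $\Lambda^u$, arbitrarily close to $x$.

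Take such a point $x$ in the support of the restriction of $\nu$ to a block. Choose coordinates in which its stable curve is vertical, and a thin rectangle $R$ whose horizontal sides pass through two of these points. The intersection of the block with a small closed ball around $x$ is a suitable set $A$.

Two chords are disjoint or equal, since they lie in weak stable manifolds. Each chord has zero measure: otherwise, flowing forward, a definite amount of $\mu$ would concentrate on an orbit segment. Hence $h$ is continuous and is the distribution function of a non-atomic measure on the ordered set of chords. Almost every chord is accumulated from both sides by sets of chords of positive measure. This gives the remaining assertions.
\end{proof}

Two consequences will be used repeatedly:
\begin{itemize}
\item[(B1)] A connected subset of $R$ on which $h$ is not constant meets the chords of a set of regular points of positive measure.
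\item[(B2)] The function $h$ is not constant on any non-trivial continuum of $\Lambda\cap R$ which contains a regular point.
\end{itemize}

\subsection{Systems of boxes and strands}

We fix a finite union $\Sigma$ of open discs which meets every orbit of $\Lambda$, the closed discs being disjoint and transverse to $X$. Two visits of an orbit to $\Sigma$ are separated by a time at least $t_*>0$.

Given boxes $R_1,\dots,R_q\subset\Sigma$ and a constant $c\geq10$, define $F=(F_1,\dots,F_q)\colon\Sigma\to\RR^{2q}$ by
$$F_i=c\,\big(h_i^2(1-h_i),\ h_i(1-h_i)^2\big)\ \text{ on }R_i,\qquad F_i=0\ \text{ elsewhere.}$$
We use the $\ell^1$ norm $|\cdot|$. Where $F_i\neq0$, the value of $h_i$ is a continuous function of $F_i$. If $U$ is a trapping neighborhood of $\Lambda$ which misses all the horizontal sides, then $F$ is continuous and compactly supported on $\Sigma\cap U$.

Each forward orbit in $\Lambda$ accumulates on a minimal set, and each minimal set meets the region $\{0<h<1\}$ of some box. By compactness we may choose the boxes, inside any prescribed neighborhood of $\Lambda$, and constants $c,T$ such that:
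\begin{equation}\label{e.return}
\text{every orbit segment of length $T$ close enough to $\Lambda$ meets $\{|F|>2\}$.}
\end{equation}
We call this a \emph{system of boxes}.

\begin{definition}
A \emph{strand} of a path $\gamma\colon[0,1]\to U$ is a continuous function $\tau\geq0$, defined on a subinterval of $[0,1]$, such that $\vf^{\tau(s)}\gamma(s)\in\Sigma$. The path $s\mapsto\vf^{\tau(s)}\gamma(s)$ is its \emph{trace}.
\end{definition}

By transversality, each visit of the orbit of $\gamma(s)$ lies on a unique maximal strand, and distinct maximal strands have disjoint graphs. If $|F|$ is bounded away from zero along the trace, then the trace stays away from $\partial\Sigma$. Such a strand extends until $s$ reaches $0$ or $1$, or $\tau$ reaches $0$, or $\tau$ tends to infinity.

\section{Aperiodic classes are quasi-attractors}\label{s.quasi}

\begin{proposition}\label{p.quasi}
The class $\Lambda$ has a basis of trapping neighborhoods.
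\end{proposition}
\begin{proof}
Fix a system of boxes, with function $F$ and time $T$. Let $U_0\setminus V_0$ be an arbitrarily small neighborhood of $\Lambda$ in which~\eqref{e.return} holds, with $U_0,V_0$ trapping. Choose a second system of boxes, disjoint from $V_0$, with function $F'$. Finally choose trapping regions $U\subset U_0$ and $V\supset V_0$ such that $U$ misses the horizontal sides of both systems and $U\setminus V$ is a neighborhood of $\Lambda$ in which~\eqref{e.return} holds for $F'$.

It is enough to show that the component of $\Int(U)$ containing $\Lambda$ is disjoint from $V_0$, since its closure is a trapping region. If it is not, we join $V_0$ to $\Lambda$ by a smooth path in $U$ which meets $\Sigma$ finitely many times. We stop it at the first point whose forward orbit never enters $V$. This gives a path $\gamma$ such that $\gamma(0)\in V_0$, the orbit of $\gamma(s)$ enters $V$ for each $s<1$, and the orbit of $\gamma(1)$ stays in $U\setminus V$.

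The orbit of a point on a chord converges to $\Lambda$, so it never enters $V$. By (B1), the functions $F$ and $F'$ are thus constant along the trace of every strand of $\gamma$. Only finitely many maximal strands take the value $0$, whereas the orbit of $\gamma(1)$ visits $\{|F'|>2\}$ infinitely often. Hence there is a positive maximal strand $\tau$, defined at $s=1$, whose trace lies in the boxes of the second system.

These boxes are disjoint from $V_0$, so $\tau$ is not defined at $0$. It is therefore defined on an interval $(s_0,1]$ and tends to infinity at $s_0$. For $s$ in this interval, the orbit of $\gamma(s)$ stays in $U_0\setminus V_0$ until time $\tau(s)$. By~\eqref{e.return} it visits $\{|F|>2\}$ at least $\tau(s)/T-2$ times before that time. With a bounded number of exceptions, the maximal strands through these visits do not reach the value $0$. They cannot cross $\tau$, so they extend to $s=1$ and stay below $\tau$. But the orbit of $\gamma(1)$ has only finitely many visits before time $\tau(1)$. We get a contradiction as $s\to s_0$.
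\end{proof}

\section{Itineraries}\label{s.itin}

We now fix a system of boxes $(R_i,A_i)$, associated with ergodic measures $\mu_i$. We let $\nu=\sum\nu_i$ be the sum of their transverse measures on $\Sigma$. By Proposition~\ref{p.quasi} there is a trapping neighborhood $U$ of $\Lambda$ which misses the horizontal sides and in which~\eqref{e.return} holds.

For $y\in\Sigma\cap U$, let $y=y_0,y_1,\dots$ be the successive visits of its orbit to $\Sigma$. Negative indices are allowed when $y\in\Lambda$. There is $N\geq1$ such that among any $N$ consecutive visits, one satisfies $|F|>2$. A visit is \emph{main} if $|F|\geq1$. We set $\eta_0=1/(10N)$.

\begin{definition}
An \emph{$\eta$-matching} between two sequences of consecutive visits $(y_j)_{j\in I}$ and $(y'_j)_{j\in I'}$ is an increasing bijection between subsets of $I$ and $I'$ such that:
\begin{itemize}
\item[--] the values of $F$ at matched visits (called \emph{partners}) differ by at most $\eta$,
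\item[--] $|F|\leq\eta$ at every unmatched visit.
\end{itemize}
We write $y\sim_\eta y'$ if $(y_j)_{j\geq0}$ and $(y'_j)_{j\geq0}$ have an $\eta$-matching which pairs $y_0$ with $y'_0$. We set $B_\eta(z)=\{y\in\Sigma\cap\Lambda:\ y\sim_\eta z\}$.
\end{definition}

Matchings have the following properties.
\begin{itemize}
\item[(M1)] The composition of an $\eta$-matching and an $\eta'$-matching is an $(\eta+\eta')$-matching.
\item[(M2)] Assume that $y^n\to y$ and $z^n\to z$ in $\Sigma\cap U$, and that the conditions defining $y^n\sim_\eta z^n$ hold for the visits occurring before a time $t_n\to\infty$. Then a subsequence of these matchings converges, and $y\sim_\eta z$.
\item[(M3)] If the forward orbits of $y,y'\in\Sigma\cap\Lambda$ stay close enough, in terms of $\eta$, then $y\sim_\eta y'$ by the \emph{natural matching}, which pairs nearly simultaneous visits.
\end{itemize}
For (M2), note that the partner of the visit of index $j$ has index at most $N(j+1)$. The visits of $y$ persist for $y^n$, and the other visits of $y^n$ in a bounded time approach $\partial\Sigma$, where $F=0$. A diagonal extraction concludes. Property (M3) is the uniform continuity of $F$.

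\begin{lemma}[Rigidity]\label{l.rigid}
Let $\eta\leq\eta_0$. If two $\eta$-matchings between pieces of the same two orbits have a pair in common, they assign the same partner to each main visit in their common domain.
\end{lemma}
\begin{proof}
Let $(j,j')$ be a common pair and $y_k$ the next main visit after $y_j$, so that $k-j\leq N$. Suppose that it has two partners, with indices $k'<k''$. By the second matching, the visits of $y'$ strictly between $j'$ and $k''$ satisfy $|F|<1+\eta$. Hence $k''-j'\leq N$. The sums of $|F(y'_l)|$ over $(j',k']$ and over $(j',k'']$ are both within $2N\eta$ of the sum of $|F(y_l)|$ over $(j,k]$. But they differ by at least $|F(y'_{k''})|\geq1-\eta>4N\eta$, a contradiction. We continue by induction, forwards and backwards.
\end{proof}

For $\eta\leq\eta_0$ and a main visit $z_k$ of $z\in\Sigma\cap\Lambda$, with $k\geq0$, we may thus define the \emph{partner map} $B_\eta(z)\to B_\eta(z_k)$. It sends $y$ to the visit of $y$ which is matched with $z_k$.

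\begin{lemma}\label{l.partner}
The partner map is continuous. If $z$ is main, it is injective and preserves $\nu$. Moreover $\nu(B_\eta(x_j))$ takes the same finite value at all the main visits $x_j$, $j\in\ZZ$, of $\nu$-almost every point $x$.
\end{lemma}
\begin{proof}
Continuity follows from (M2) and the uniqueness of the partner. Two points with the same image lie on one orbit, and they define two matchings of that orbit with the orbit of $z$ having a common pair. If $z$ is main, Lemma~\ref{l.rigid} shows that the two points coincide. The map is then injective and piecewise a holonomy, so it preserves $\nu$.

It follows that $\nu(B_\eta(\cdot))$ does not decrease under the first return map to the main points. It is finite since $B_\eta(z)\subset\{|F|\geq1/2\}$. The return map preserves a finite measure, so this function is almost everywhere invariant.
\end{proof}

\section{Continua which travel in one piece}\label{s.continua}

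We say that $\Lambda$ is \emph{crossing} if $F$ is not constant on some continuum of $\Sigma\cap\Lambda$. In this section we assume that $\Lambda$ is crossing.

\begin{lemma}\label{l.tame}
For any small $\eta>0$ there is a continuum $C$ in some $R_i\cap\Lambda$ such that $h_i$ is not constant on $C$ and $y\sim_\eta y'$ for all $y,y'\in C$.
\end{lemma}
\begin{proof}
A path in $\Sigma\cap U$ can leave $R_i$ only through a vertical side. Hence there is $\delta>0$ such that any path along which $F$ oscillates by at least $\eta/2$ has a subpath in some $R_i$ along which $h_i$ oscillates by $3\delta$. Call a path \emph{wide} if it lies in some $R_i\cap U$ and $h_i$ oscillates by at least $\delta$ along it. A path along which $F$ oscillates by $\eta/2$ thus has two disjoint wide subpaths. The length of wide paths is bounded below.

\begin{claim}
For any $L>0$ and any trapping neighborhood $U'\subset U$ of $\Lambda$, there is a wide path in $U'$ such that $F$ oscillates by less than $\eta/2$ along the trace of each of its strands $\tau\leq L$.
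\end{claim}

Suppose that this fails for some $L$ and $U'$. It then fails for all smaller neighborhoods, so by Lemma~\ref{l.neutral} we may assume that $\|D\vf^t\|\leq Ce^{\eps t}$ on $U'$, with $e^{\eps L}<2$. Since $\Lambda$ is crossing and $\eta$ is small, $\Sigma\cap U'$ contains a smooth path $\gamma$ along which $F$ oscillates by $\eta/2$. Each of its two wide subpaths has a strand $\tau\leq L$ whose trace has the same property. By induction $\gamma$ has $2^n$ strands $\tau\leq nL$ with disjoint domains and wide traces. The total length of these traces is at most a constant times $e^{\eps nL}$. For large $n$ this is a contradiction, and the claim is proved.

\medskip
Let $\gamma$ be a path given by the claim. Consider a visit of $\gamma(s_0)$ with $|F|\geq\eta$, at a time $t<L$. Along its strand we have $|F|\geq\eta/2$ as long as $\tau\leq L$. Since $\gamma$ lies in $\Sigma$, a strand is either identically zero or positive. So this strand is defined on all of $[0,1]$ with values below $L$, unless it reaches the value $L$ at some first point $s_1$.

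In the latter case, the orbit of $\gamma(s_1)$ visits $\{|F|>2\}$ at least $L/T-2$ times during $(0,L)$. The strands of these visits extend back to $s_0$ below the given one. Hence $t\geq t_*(L/T-2)$.

Thus every visit with $|F|\geq\eta$ occurring before time $\min(L,\,t_*(L/T-2))$ lies on a strand $\tau\leq L$ defined on $[0,1]$. These strands provide an $\eta$-matching, up to that time, between any two points of $\gamma$. Let $L\to\infty$ and let $U'$ shrink to $\Lambda$. By (M2), a Hausdorff limit of the paths is the required continuum.
\end{proof}

\begin{proposition}\label{p.limit}
For any $\eta>0$ there is a non-empty invariant compact set $K\subset\Lambda$ with the following property. Each orbit of $K$ meets, at arbitrarily large positive and negative times, a continuum $Y\subset K\cap\Sigma$ such that
\begin{equation}\label{e.Y}
\nu(Y)>0,\qquad |F|\geq1\text{ on }Y,\qquad y\sim_\eta y'\ \text{ for all }y,y'\in Y.
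\end{equation}
\end{proposition}
\begin{proof}
We may assume that $\eta$ is small. Let $C\subset R_i$ be given by Lemma~\ref{l.tame} for $\eta/2$, and fix $z\in C$. For each index $k\geq0$ with $|F(z_k)|>2$, let $\Pi_k$ be the partner map and $C_k=\Pi_k(C)$. This is a continuum contained in $B_{\eta/2}(z_k)$. Let $Y$ be any Hausdorff limit of the $C_k$ as $k\to\infty$. By (M1) and (M2), it has the last two properties in~\eqref{e.Y}.

By (B1), $C$ meets the chords of a set $A'\subset A_i$ of positive measure. Choose $y(a)\in C\cap W(a)$ measurably for $a\in A'$. Chords are uniformly contracted. So for $k$ at least equal to some index $k_0$ as above, the orbit of $a$ has a visit $a^{(k)}$ naturally matched with $\Pi_k(y(a))$, with tolerance $\eta/2$. The distance between these two visits tends to zero uniformly in $a$.

The set $M_k=\{a^{(k)}:a\in A'\}$ lies in $B_\eta(z_k)$. It has positive measure, since its backward iterates under the return map cover $A'$. By rigidity, $M_k$ is the image of $M_{k_0}$ under the partner map $B_\eta(z_{k_0})\to B_\eta(z_k)$. By Lemma~\ref{l.partner} its measure does not depend on $k$. Every neighborhood of $Y$ contains some $M_k$, so $\nu(Y)>0$.

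Let $K=\bigcap_t\overline{\vf^{[t,\infty)}(C)}$. The orbit of a point of $C$ visits the sets $C_k$ with uniformly bounded gaps. Hence the forward orbit of any point of $K$ meets a limit continuum $Y\subset K$ within a bounded time. Since $K$ is invariant, the proposition follows.
\end{proof}

Since $\nu$ has no atom, the continua $Y$ are non-trivial.

\section{A criterion for attraction}\label{s.attract}

\begin{proposition}\label{p.attract}
Let $K\subset\Lambda$ be a non-empty invariant compact set. Assume that each of its orbits meets a non-trivial continuum of $K$ contained in a transverse surface. Then $K$ is asymptotically stable. In particular $K=\Lambda$.
\end{proposition}

The last assertion follows from the first one by chain transitivity. The rest of this section is devoted to the proof.

\subsection{Crossed points}

A point $x\in K$ which is typical for an ergodic measure is \emph{crossed} if, in a transverse surface through $x$, every neighborhood of $x$ contains a continuum of $K$ which meets both sides of the stable curve of $x$. This property is invariant under the flow.

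\begin{lemma}\label{l.crossed}
The crossed points have full measure for any invariant measure on $K$.
\end{lemma}
\begin{proof}
Take a box for an ergodic measure on $K$. By holonomy, a regular point of $A\cap K$ lies on a non-trivial continuum $Y\subset K\cap R$. By (B2), $h(Y)$ is a non-trivial interval. If $a$ is regular and $h(a)$ is interior to it, then $Y$ has subcontinua which meet both sides of $W(a)$ and lie in arbitrarily small neighborhoods of $W(a)$. They stay away from the endpoints of this chord.

Almost every $x$ has such points $a$ arbitrarily far in its past. The holonomy from $a$ to $x$ sends $W(a)$ to an arbitrarily small arc of the stable curve of $x$. It sends these subcontinua to the required ones.
\end{proof}

\subsection{Finite-time stable sets}

For $z$ near $\Lambda$, let $N_z$ be the disc through $z$ normal to $X$, identified with a ball in $X(z)^\perp$. Let $g\colon N_z\to N_{\vf^{t_0}z}$ be the holonomy. By dissipation and Lemma~\ref{l.neutral}, we may choose $t_0$ large, a constant $E\geq2$ and the radius of the discs so that, for all $z$ near $\Lambda$,
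$$\|Dg\|\leq E\ \text{ on }N_z,\qquad|\det Dg(0)|\leq E^{-100}.$$
Let $Q$ bound $\|Dg^{-1}\|$ and $\|D^2g\|$. We write $g^k$ for the compositions along the orbit.

A line in $N_z$ and its images under $Dg^k(0)$ define orthonormal coordinates $(u,v)$ in the successive discs, in which these lines are vertical. The $k$-th derivative is then
$$\begin{pmatrix}a_k&0\\c_k&b_k\end{pmatrix}.$$
The following is a finite-time topological version of the stable manifold theorem used in~\cite{CP}.

\begin{lemma}\label{l.shadow}
There is $r_*>0$ with the following property. Assume that $|a_0\cdots a_{k-1}|\geq E^{-10k}$ for all $k\leq n$, and let $r\leq r_*$. Then any continuum in $[-r,r]^2\subset N_z$ which joins the two vertical sides contains a point $y$ with $|g^k(y)|\leq2rE^{-89k}$ for all $k\leq n$.
\end{lemma}
\begin{proof}
Put $\alpha_k=|a_0\cdots a_{k-1}|\in[E^{-10k},E^k]$, and
$$r_k=r\prod_{j<k}2|b_j|,\qquad w_k=Q\sum_{j=k}^{n-1}r_j^2\,\frac{\alpha_k}{\alpha_{j+1}}.$$
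Since $|a_jb_j|\leq E^{-100}$, we have $r_j\leq rE^{-89j}$. For $j\geq k$ we also have $r_j/r_k\leq\alpha_k/\alpha_j\leq E^{11j}$ and $\alpha_k/\alpha_{j+1}\leq E^{11j+10}$. Hence $w_k\leq2QE^{10}\,r\,r_k$.

Let $\Delta_k=[-w_k,w_k]\times[-r_k,r_k]$. If $r_*$ is small, then $w_k\leq r_k$ and the nonlinear part of $g$ is at most $Qr_k^2$ on $\Delta_k$. Since $|b_k|\geq1/Q$, the image $g(\Delta_k)$ lies in
$$|v|\leq|b_k|r_k+Ew_k+Qr_k^2\leq r_{k+1}.$$
Since $|a_k|w_k-Qr_k^2=w_{k+1}$, the vertical sides of $\Delta_k$ are sent, in some order, into $\{u\leq-w_{k+1}\}$ and $\{u\geq w_{k+1}\}$. So the image of a continuum joining the vertical sides of $\Delta_k$ within $\Delta_k$ contains a continuum with the same property in $\Delta_{k+1}$. By induction we find a point with $g^k(y)\in\Delta_k$ for all $k\leq n$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.attract}}

Let $z$ be at a small distance $d>0$ from $K$, and define $n$ by $E^{-10(n+1)}<d\leq E^{-10n}$. There is $y\in K\cap N_z$ with $|y|\leq2d$. Until time $nt_0$, the orbit of $z$ stays within a constant times $E^nd\leq d^{9/10}$ of $K$. It is enough to prove that, for $d$ small,
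\begin{equation}\label{e.half}
\dist(\vf^{nt_0}z,K)\leq d/2,
\end{equation}
since asymptotic stability follows by iterating this estimate.

Suppose that~\eqref{e.half} fails for a sequence of points $z$ with $d\to0$. The second derivative of $g^n$ on the ball of radius $2d$ is at most $QE^{2n}$. If $\|Dg^n(0)\|\leq1/8$, we get $|g^n(y)|\leq d/4+2QE^{2n}d^2\leq d/2$. Hence $\|Dg^n(0)\|\geq1/8$. We take the direction most contracted by $Dg^n(0)$ as the vertical line, so that $|a_0\cdots a_{n-1}|\geq1/8$.

\paragraph{\it Good times.}
Call $m<n$ \emph{good} if $|a_m\cdots a_{l-1}|\geq E^{-10(l-m)}$ for all $l\in[m,n]$. We count these times as in Pliss's lemma. Starting from $0$, advance by one step from a good time, and jump from any other time to an index $l$ which violates the inequality. If $G$ single steps are made, then $1/8\leq E^{G-10(n-G)}$, so $G\geq(10n-3)/11$. For $n$ large there are thus at least $n/3$ good times in $[0,n/2]$.

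Consider the measures $\frac1n\sum\delta_{\vf^{mt_0}z}$, the sum being over these good times. A subsequence converges to a non-zero measure which is dominated by a $\vf^{t_0}$-invariant probability on $K$. The crossed points form a flow-invariant set, so by Lemma~\ref{l.crossed} they have full measure for that probability. We can therefore choose good times $m\leq n/2$ such that $z'=\vf^{mt_0}z$ converges to a crossed point $x$, and such that the coordinates in $N_{z'}$ converge.

\paragraph{\it Shadowing.}
The limit vertical direction at $x$ is exponentially contracted, so it is tangent to the stable curve. Fix $r\leq r_*$ so small that the stable curve of $x$ crosses $[-2r,2r]^2$ as a nearly vertical graph. By (P2) we may also require that this graph contains every point $y$ of the square with $|g^k(y)|\leq2rE^{-89k}$ for all $k\geq0$.

Let $Y\subset K\cap[-r/2,r/2]^2$ be a continuum which meets both sides of the stable curve. Join it to the lines $u=\pm2r$ by two horizontal segments disjoint from that curve. Project the resulting continuum to $N_{z'}$ along the flow and cut the segments at $u=\pm r$. By Lemma~\ref{l.shadow}, it contains a point $y'$ with $|g^k(y')|\leq2rE^{-89k}$ for $k\leq n-m$.

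If $y'$ belonged to the segments along a subsequence, a limit of these points would lie both on the segments and on the stable curve of $x$. So $y'\in K$ for $d$ small, and
$$\dist(\vf^{nt_0}z,K)\leq2rE^{-89n/2}\leq d/2.$$
This contradiction proves the proposition.\qed

\section{Construction of a section}\label{s.section}

\begin{theorem}\label{t.section}
There is a $C^2$ map $\Theta$ from a neighborhood of $\Lambda$ to $\RR/\ZZ$ such that $X\cdot\Theta>0$.
\end{theorem}

When $\Lambda$ is crossing, Propositions~\ref{p.limit} and~\ref{p.attract} show that, for every $\eta>0$, each orbit of $\Lambda$ meets continua satisfying~\eqref{e.Y} at arbitrarily large positive and negative times. We first deduce that the class does not overlap itself along stable manifolds.

\subsection{No overlap}

\begin{proposition}\label{p.overlap}
If $\Lambda$ is crossing, then $W^s(x)\cap\Lambda=\{x\}$ for $\nu$-almost every $x$.
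\end{proposition}
\begin{proof}
Let $x$ satisfy the last assertion of Lemma~\ref{l.partner} for all small rational tolerances. We also assume that, for some $i$, it has main visits $x_l$ with arbitrarily negative $l$ which are regular points of $A_i$. Let $y\in W^s(x)\cap\Lambda$, and let $(y_j)_{j\in\ZZ}$ be the visits of its orbit. By (M3), the late visits of $x$ and $y$ are naturally matched, with a tolerance tending to zero.

Fix a rational $\eta\leq\eta_0/3$. Choose a late natural pair $x_n\sim_\eta y_{n'}$ with $|F(x_n)|>2$. Choose $j$ very negative such that $y_j$ belongs to a continuum $Y$ satisfying~\eqref{e.Y}. The image $Y'$ of $Y$ under the partner map has positive measure and lies in $B_\eta(y_{n'})\subset B_{2\eta}(x_n)$.

For any main visit $x_l$ with $l<n$, the partner map $B_{2\eta}(x_l)\to B_{2\eta}(x_n)$ is onto up to a null set, because the two sets have the same measure. So some $w\in Y'$ belongs to all these images. The past of $w$ is $2\eta$-matched with the past of $x_n$ as far back as we wish, and $\eta$-matched with the past of $y_{n'}$ back to the index $j$. Composing, we see that the natural matching of the late visits of $x$ and $y$ extends arbitrarily far into the past as a $3\eta$-matching.

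By rigidity, the partner $y_{l'}$ of a main visit $x_l$ depends neither on the extension nor on $\eta$. Hence $F(y_{l'})=F(x_l)$. If $x_l$ is a regular point of $A_i$, this gives $y_{l'}\in W(x_l)$.

Write $x_l=\vf^{-t}x$. The orbit of $y$ then meets $\vf^t(W^s_{loc}(x_l))\subset W^s(x)$. It meets $W^s(x)$ only at $y$, so $d(x,y)\leq Ce^{-\lambda t}$. Letting $l\to-\infty$, we obtain $y=x$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.section}}

We first build a continuous map $\Lambda\to\RR/\ZZ$ whose lift is non-decreasing and unbounded along each forward orbit. To a continuous compactly supported function $\psi\geq0$ on $\Sigma\cap\Lambda$ we associate
$$H_\psi(x)=\sum(1-t)\,\psi(y),\quad\text{summed over }(y,t)\in(\Sigma\cap\Lambda)\times[0,1)\text{ with }\vf^ty=x.$$
This function is continuous on $\Lambda$, except that it jumps by $\psi(y)$ when the flow crosses $\Sigma$ at $y$. That amount is lost at constant speed during the next unit of time.

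\paragraph{\it First case: $\Lambda$ is not crossing.}
No component of the compact set $\Lambda\cap\{|F|\geq1/2\}$ meets both $\{|F|\geq1\}$ and $\{|F|=1/2\}$. Hence some clopen subset contains the first part and avoids the second. It is compact and open in $\Sigma\cap\Lambda$, and every orbit visits it infinitely often. If $\psi$ is its indicator function, then $-H_\psi\bmod1$ has the required properties.

\paragraph{\it Second case: $\Lambda$ is crossing.}
Fix $i$. By Proposition~\ref{p.overlap} and recurrence, some orbit passes through three regular points of $A_i$, each of which is the only point of $\Lambda$ on its chord. The holonomy between two of them preserves or exchanges the left and right sides of the chords. For at least one of the three pairs it preserves them. We thus get points $a$ and $b$, with $b$ in the future of $a$, and a side-preserving holonomy $P(y)=\vf^{\tau(y)}y$ from a small neighborhood $O_a$ of $a$ in $R_i$ onto a neighborhood $O_b$ of $b$. Exchanging left and right if necessary, we assume that $W(a)$ is on the left of $W(b)$.

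The indicator function of the right side of $W(b)$ is continuous on $(R_i\cap\Lambda)\setminus\{b\}$. Multiplying it by a cut-off which vanishes near $b$, we get a continuous function $\rho\colon R_i\cap\Lambda\to[0,1]$ that agrees with it outside a compact subset of $O_b$. Let $\rho'$ be equal to $\rho\circ P$ on $O_a\cap\Lambda$, and to the indicator function of the right side of $W(a)$ elsewhere. It is continuous because $P$ preserves the sides.

The function $\psi_i=\rho'-\rho$ is non-negative and has compact support in $\Int(R_i)\cap\Lambda$. It equals $1$ at the points where $h_i$ belongs to some open interval $J_i$ between $h_i(a)$ and $h_i(b)$. Define
$$G_i(x)=\sum\rho'(y)\bmod1,\quad\text{summed over }y\in O_a\cap\Lambda,\ 0\leq t<\tau(y)\text{ with }\vf^ty=x.$$
Modulo $1$, the function $\rho'$ has compact support in $O_a$ and $\rho$ has compact support in $O_b$. So $G_i$ is continuous and constant along the orbits, except for a jump $\rho'-\rho=\psi_i\bmod1$ across $R_i$. Therefore $G_i-H_{\psi_i}$ is a continuous map $\Lambda\to\RR/\ZZ$. Its lift is non-decreasing along the orbits and gains $\psi_i(y)$ after each visit $y$.

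We take the sum of these maps over $i$, and check that it is unbounded along each forward orbit. Take $\eta$ small with respect to the intervals $J_i$. The orbit meets a continuum $Y$ satisfying~\eqref{e.Y}. Since $\nu(Y)>0$, there is a point of $Y$ whose orbit visits, for some $i$, infinitely often the part of $R_i$ where $h_i$ is in the middle third of $J_i$. The partners of these visits satisfy $h_i\in J_i$, and so $\psi_i=1$.

\paragraph{\it Smoothing.}
We conclude by the averaging argument of Schwartzman~\cite{Sc} (see also~\cite{Fr}). By compactness, the lift gains at least $1$ along any orbit segment of some fixed length $T_1$. Approximate the map uniformly by a smooth circle-valued map $\Theta_0$ defined near $\Lambda$. Let $\Delta_t(x)$ be the increment of its lift along $\vf^{[0,t]}(x)$, and put $\Theta=\Theta_0+\frac1{T_1}\int_0^{T_1}\Delta_t\,dt$. Then $X\cdot\Theta=\Delta_{T_1}/T_1>0$ near $\Lambda$.\qed

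\section{Tori and solenoids}\label{s.class}

\subsection{Topology of the section}

In the interior of a small trapping neighborhood of $\Lambda$, the level set $\Theta=0$ is a $C^2$ surface. Its return map $f$ is an orientation-preserving embedding which contracts the area form $i_X\mathrm{vol}$. Let $\Lambda_0$ be the trace of $\Lambda$.

By Proposition~\ref{p.quasi}, $\Lambda_0$ is the decreasing intersection of compact surfaces $S_k$ with $f(S_k)\subset\Int(S_k)$. We keep only the components which meet $\Lambda_0$. Since $\Lambda$ is connected, they are cyclically permuted; let $p_k$ be their number. None of them is closed, since $f$ contracts the area.

We use \v Cech cohomology with rational coefficients. The set $\cA_k=\bigcap_nf^n(S_k)$ has $p_k$ components. Its cohomology is the direct limit of $H^*(S_k)$ under $f^*$, so it is finite-dimensional and gives the same Lefschetz numbers as $S_k$. Since $\cA_k$ has zero area, its dimension is at most $1$, and the restriction $\check H^1(\cA_k)\to\check H^1(\cA_{k+1})$ is onto. For large $k$ these maps are thus isomorphisms. Their common rank $\beta$ is a multiple of $p_k$. There are two cases.
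\begin{itemize}
\item[--] If $p_k\to\infty$, then $\beta=0$.
\item[--] Otherwise $p_k=p$ for large $k$. For each $n\geq1$, the map $f^n$ has no fixed point in $S_k$ when $k$ is large. So all the powers of $f^*$ have the same trace on $\check H^0$ and on $\check H^1$. Both actions are invertible, so they have the same characteristic polynomial. Hence each component of $\cA_k$ has first Betti number $1$, and $f^p$ acts trivially on its cohomology.
\end{itemize}

The complement of a component of $\cA_k$ in $S_k$ has finitely generated homology, so its ends are annuli. The component therefore has a basis of neighborhoods in which its complement is a union of annuli. These neighborhoods are discs in the first case and annuli in the second. For $n$ large, the corresponding component of $f^n(S_k)$ lies in a small one. Filling its holes, we get a disc or an annulus which $f^{p_k}$ maps into its interior.

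\subsection{Proof of Theorem~\ref{t.main}}

\paragraph{\it First case: $p_k\to\infty$.}
After extraction we have nested periodic discs, and a semi-conjugacy from $\Lambda_0$ to an odometer whose fibers are the components of $\Lambda_0$. Take a box in the section for an ergodic measure. Suppose that the component of a regular point is non-trivial. By (B2) and (B1), it meets the chords of a set of points of positive measure. Asymptotic points lie in the same fiber, so this fiber has positive measure, which is impossible. Hence the singleton fibers have positive measure in the odometer, and full measure by ergodicity. So $\Lambda$ is a generalized solenoid.

\paragraph{\it Second case: $p_k$ is bounded.}
The components of $\Lambda_0$ are non-trivial continua. By Proposition~\ref{p.attract}, $\Lambda$ is asymptotically stable, so $\cA_k=\Lambda_0$ for large $k$. By (B2), $\Lambda$ is crossing.

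Let $S$ be one of the annuli. We now denote by $f$ its first return map and by $\Lambda_0$ the continuum $\Lambda\cap S=\bigcap_n f^n(S)$. The complement $S\setminus\Lambda_0$ consists of two annuli $O^\pm$, each mapped into itself. Let $\nu$ now denote the transverse measure of $\mu_1$ on $S$, normalized. By Proposition~\ref{p.overlap}, the stable curve of almost every $x$ meets $\Lambda_0$ only at $x$.

\begin{claim}
For almost every $x$, one half of the stable curve lies in $O^+$ and the other in $O^-$.
\end{claim}
\begin{proof}
Otherwise, by ergodicity, both halves lie almost surely in the same annulus, say $O^+$. Close an arc of the stable curve of $x$ into a Jordan curve through $O^+$. Let $H_x$ be the part of $\Lambda_0$ that it separates from $O^-$. This set does not depend on the choices, since $O^+$ becomes simply connected once its boundary circle is capped. Hence $f(H_x)=H_{f(x)}$, and $\nu(H_x)$ is almost everywhere constant.

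By (B2) and (B1), there are two typical chords $W(x),W(x')$ of a box in $S$ which bound a strip $Z$ of positive measure, crossed by a continuum of $\Lambda_0$. The boundary of $Z$ lies in $O^+\cup\{x,x'\}$. Comparing winding numbers modulo $2$, we see that the symmetric difference of $H_x$ and $H_{x'}$ is $\Lambda_0\cap Z$, up to the points $x,x'$.

Each component of $\Lambda_0\cap Z$ contains $x$ or $x'$, so this set is a continuum. Each component of $(\Lambda_0\cap Z)\setminus\{x\}$ accumulates on $x$, from the same side of $W(x)$. So $(\Lambda_0\cap Z)\setminus\{x\}$ is contained in $H_x$ or disjoint from it. Thus $\nu(H_x)-\nu(H_{x'})=\pm\nu(Z)\neq0$, a contradiction.
\end{proof}

The stable curve of a typical point $x$ therefore extends to an arc which joins the two boundary circles and meets $\Lambda_0$ only at $x$. In the universal cover, let $L(\tilde x)$ be the part of $\tilde\Lambda_0$ on the left of the lifted arc through $\tilde x$. It does not depend on the extension. It is open in $\tilde\Lambda_0$, and $L(\tilde x)\cup\{\tilde x\}$ is closed. The arcs through two distinct points can be chosen disjoint, so these sets are totally ordered by inclusion. The lift $\tilde f$ preserves this order.

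Let $\pi(\tilde x)$ be the signed measure of the set between a fixed $L(\tilde x_0)$ and $L(\tilde x)$. This function is strictly increasing on typical points, commutes with the unit translation, and sends the lift of $\nu$ to the Lebesgue measure. It satisfies $\pi\circ\tilde f=\pi+\alpha$ for some $\alpha$. Since its values are dense, the formula
$$\pi(\tilde y)=\inf\{\pi(\tilde x):\ \tilde y\in L(\tilde x)\}$$
extends it continuously to $\tilde\Lambda_0$. We obtain a semi-conjugacy to the rotation by $\alpha$.

The fiber of a typical regular point $x$ of a box lies between chords arbitrarily close to $W(x)$. It is thus contained in $W(x)\cap\Lambda_0=\{x\}$. By ergodicity almost every fiber is a singleton. Since there is no periodic point, $\alpha$ is irrational. So $\Lambda$ is a generalized irrational torus.\qed

\subsection{Proof of Corollary~\ref{c.seifert}}

A generalized irrational torus $\Lambda$ is the mapping torus of $f|_{\Lambda_0}$, and $f$ acts trivially on $\check H^1(\Lambda_0)=\QQ$. Hence $\check H^2(\Lambda)\neq0$.

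The attractor $\cA$ of $\cU$ has zero volume, hence dimension at most $2$. So $\check H^2(\cA)\to\check H^2(\Lambda)$ is onto. Since $\check H^2(\cA)=H^2(\cU)$, tori are excluded in the first case. In the second case, Alexander duality gives a bounded component of $\RR^3\setminus\Lambda$. It is invariant, which contradicts the contraction of the volume.

Every aperiodic class is thus a generalized solenoid. Each disc $D_k$ contains a point of period $p_k$, by Brouwer's theorem.\qed

\subsection{Proof of Corollary~\ref{c.doubling}}

Take a disc section $S$ whose forward orbit lies in the given neighborhood. In a $C^2$ parametrization of $S$, some iterate $f^m$ of the return map contracts the Euclidean area. It has zero entropy.

For any ergodic measure other than a hyperbolic sink, both halves of the stable curve of almost every point contain points outside $\bigcap_nf^n(S)$ (see the proof of Lemma~\ref{l.box}). Iterating backwards, we see that both stable branches of almost every point reach $\partial S$. So $f^m$ is mildly dissipative in the sense of~\cite{CPT}.

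By~\cite[Section 1.e]{CPT}, the set of periods of such a map is contained in the union of a finite set and finitely many sequences $\{m_i2^j:j\geq0\}$. The $p_k$ are periods of $f$, so their odd parts are bounded. Since $p_k$ divides $p_{k+1}$, the odd part is eventually constant.\qed

\section{Mild dissipation in families}\label{s.family}

We prove Theorem~\ref{t.family}. The position of a stable arc is determined by its future, whereas lying in an invariant set is a condition of exponentially small volume on its past. We impose this condition at many points and perturb there independently. The discretization is in the spirit of~\cite{KH}.

\subsection{Random perturbations}

For each small dyadic number $\rho$, fix a $\rho$-dense and $\rho$-separated set in $\cU$. Around each of its points $o$, fix a smooth non-negative cut-off $\chi_{\rho,o}$ at scale $\rho$, equal to $1$ on $B(o,10\rho)$ and supported in $B(o,20\rho)$. Identifying vectors with constant vector fields in the charts of a finite atlas, we put
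$$\zeta=\delta\sum_{\rho,o}\rho^{r+1}\chi_{\rho,o}\,\theta_{\rho,o},$$
where the $\theta_{\rho,o}$ are independent and uniformly distributed in $[-1,1]^3$. The $C^r$ norm of $\zeta$ is $O(\delta)$. For $\delta$ small, all the fields $X_p+\zeta$ enter $\cU$, have divergence at most $-\kappa<0$ and have Lipschitz constant at most $L$. We set
$$\eps=\frac{\kappa}{12(r+3)}.$$

Suppose that the conclusion of the theorem fails for $X=X_p+\zeta$. By Lemma~\ref{l.neutral}, there are an invariant compact set $K$ near an aperiodic class, an arc $\gamma\subset K$ of a stable manifold, and rational constants $C,C_1,\lambda>0$ such that:
\begin{itemize}
\item[(D1)] $K$ is $1/C$-far from $\partial\cU$, $|X|\geq1/C$ on $K$, and $\|D\vf^t\|\leq Ce^{\eps t}$ along orbit segments $1/C$-close to $K$;
\item[(D2)] $\gamma$ is transverse to $X$, is disjoint from $\vf^t\gamma$ for $t>0$, and $\operatorname{diam}(\vf^t\gamma)\leq C_1e^{-\lambda t}$;
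\item[(D3)] if $y$ is $1/C$-close to the middle half of $\gamma$ and $\dist(\vf^ty,\vf^t\gamma)\leq3C_1e^{-\lambda t}$ on $[0,n]$, then $\dist(y,\gamma)\leq Ce^{-\lambda n/2}$.
\end{itemize}
Property (D3) comes from (P3). When the stable manifold is that of a periodic point, we take $\gamma$ small and away from that point to get (D2).

We call $(p,K,\gamma)$ a \emph{defect} of $\zeta$. It is enough to show that, for fixed constants, almost no $\zeta$ has a defect. The events below are projections of Borel sets, hence measurable.

\subsection{Marked defects}

Fix a large integer $q$ and a small time $s>0$, depending on the constants. For large integers $m$, put
$$n=4(L+2\eps+\lambda)\,m/\lambda,\qquad\sigma=e^{-\eps m/2},$$
and let $\rho$ be the dyadic number in $(\frac12e^{-2\eps m},e^{-2\eps m}]$. A \emph{marking} of a defect is a choice of points $y_1,\dots,y_q$ in the middle half of $\gamma$ such that
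$$\dist(y_i,\vf^t\gamma)>\sigma\ \text{ for }t\in[s,n+s],\qquad d(y_i,\vf^ty_j)>\sigma\ \text{ for }i\neq j,\ |t|\leq s.$$

Every defect has a marking for all large $m$. Indeed, by transversality, the points of $\gamma$ within $\sigma$ of $\vf^{[k,k+1]}(\gamma)$ form a set of length $O(\sigma+e^{-\lambda k})$. The sum over $k_0\leq k\leq n+s$ is small when $k_0$ and $m$ are large. By (D2), the times in $[s,k_0]$ do not contribute once $\sigma$ is small. The points $y_i$ are then chosen one after the other, each excluding a further set of length $O(\sigma)$.

It remains to prove that the probability of having a marked defect tends to zero as $m\to\infty$.

Let $o_i$ be a point of the net at scale $\rho$ within $\rho$ of $\vf^{-s}y_i$, and let $B_i=B(o_i,30\rho)$. These balls are disjoint, and for large $m$:
\begin{itemize}
\item[(A1)] the orbits of the points $y_j$ avoid all the balls during $[0,n]$;
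\item[(A2)] if $y\in\gamma$ is at distance $O(\rho)$ from $y_j$, its orbit avoids all the balls during $[-m,0]$, apart from a passage through $B_j$ at times close to $-s$.
\end{itemize}
Property (A1) is immediate, as is (A2) on $[-2s,0]$. If $\vf^{-t}y\in B_i$ with $t\in[2s,m]$, then by (D1) the distance from $y_j$ to $\vf^{t-s}y_i$ is $O(\rho e^{\eps m})$. This is smaller than $\sigma$ and contradicts the definition of a marking.

\subsection{Proof of Theorem~\ref{t.family}}

Let $D=L+2\lambda$. The \emph{type} of a marked defect consists of the points $o_1,\dots,o_q$ and of the cells containing $p$ and $y_1$ in fixed grids of mesh $e^{-Dn}$. There are $O(e^{D(d+3)n}\rho^{-3q})$ types.

Fix a type, and fix all the random coefficients except $\theta_i=\theta_{\rho,o_i}$ for $1\leq i\leq q$. Suppose that some value $\theta^*$ of these has a marked defect of this type, with parameter $p^*$, vector field $X^*$ and marked points $y_i^*$. Let $\Omega$ be the set of points whose backward $X^*$-orbit stays in $\cU$ during the time $m-2s$. Its volume is $O(e^{-\kappa m})$. Let $G_i(\theta_i)$ be the image of $y_i^*$ at time $-2s$ under the field obtained from $X^*$ by replacing $\theta_i^*$ with $\theta_i$.

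\begin{claim}
If $\theta$ has a marked defect of the same type, then $G_i(\theta_i)\in\Omega$ for each $i$.
\end{claim}
\begin{proof}
Let $X,\gamma,y_i$ be the data of this defect. Let $X'$ be the field with parameter $p^*$ and coefficients $\theta$. It is $O(e^{-Dn})$-close to $X$, and equals $X^*$ outside the balls $B(o_i,20\rho)$.

By (A1), the $X^*$-orbits of the points $y_i^*$ during $[0,n]$ are $X'$-orbits. By Gronwall's inequality, they stay $O(e^{-2\lambda n})$-close to their $X$-orbits, and the $X$-orbit of $y_1^*$ stays equally close to that of $y_1$. With (D2) for $X^*$, this shows that the $X$-orbit of $y_i^*$ satisfies the hypothesis of (D3). Hence $y_i^*$ is $Ce^{-\lambda n/2}$-close to a point $y\in\gamma$, which is at distance $O(\rho)$ from $y_i$.

During $[-m,0]$, the $X'$-orbit of $y_i^*$ stays at distance $O(e^{Lm-\lambda n/2})=o(\rho)$ from the $X$-orbit of $y$, which lies in $K$. By (A2), it passes through $G_i(\theta_i)$ at time $-2s$, and during $[-m,-2s]$ it is an $X^*$-orbit contained in $\cU$.
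\end{proof}

For every $\theta_i\in[-1,1]^3$, the orbit defining $G_i$ crosses the ball $B(o_i,10\rho)$ near its center, and it spends a time comparable to $\rho$ in the support of the cut-off. By the variational equation,
$$DG_i(\theta_i)=\rho^{r+2}\,c(\theta_i)\,(M_i+o(1)).$$
Here $c$ is a scalar bounded above and below by positive constants, and $M_i$ is a matrix independent of $\theta_i$, bounded together with its inverse. Integrating along segments, we see that $G_i$ is injective. Its Jacobian is at least a constant times $\rho^{3(r+2)}$. So the probability that $G_i(\theta_i)\in\Omega$ is $O(e^{-\kappa m}\rho^{-3(r+2)})$.

The $\theta_i$ are independent. Integrating over the other coefficients and summing over the types, we bound the probability of a marked defect by a constant times
$$e^{D(d+3)n}\big(e^{-\kappa m}\rho^{-3(r+3)}\big)^q=O\big(e^{D(d+3)n-q\kappa m/2}\big).$$
Since $n$ is a fixed multiple of $m$, this tends to zero if $q$ is large enough. Theorem~\ref{t.family} is proved.\qed

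\end{document}
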